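\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\genus}{\mathrm{g}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\HS}{\mathrm{HS}}

\title[The first eigenvalue in large genus]{Hyperbolic Surfaces whose First Eigenvalue Exceeds $1/4$ by More than the Random Matrix Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\epsilon>0$ and every sufficiently large $\genus$ there is a closed hyperbolic surface of genus $\genus$ whose first non-zero Laplace eigenvalue is at least $\frac14+\genus^{-1/2-\epsilon}$. The margin is larger, by a power of the genus, than the scale $\genus^{-2/3}$ of the spectral edge of a random surface. We first construct an approximate resolvent, with pointwise error bounds, on a random cover of the Bolza surface. We then move the cover slightly in Teichm\"uller space so that all of its lowest eigenvalues increase to second order. The argument includes an independent proof that surfaces with $\lambda_1>1/4$ exist in every large genus.
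\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed connected oriented surface of genus $\genus\geq2$ with a metric of curvature $-1$. Denote the eigenvalues of its positive Laplace operator $\Delta$ by $0=\lambda_0<\lambda_1\leq\lambda_2\leq\ldots$. A basic extremal problem is to determine
$$
 \Lambda(\genus)=\sup\{\lambda_1(X)\mid X\textrm{ has genus }\genus\}.
$$
The following is known (see \cite{Pe} for a survey).
\begin{itemize}
\item In genus two, Strohmaier and Uski \cite{SU} computed $\lambda_1=3.838887\ldots$ for the Bolza surface and conjectured that this is $\Lambda(2)$. The bound $\Lambda(2)<3.8389$ is proved in \cite{Bon,KMP}.
\item Huber \cite{Hu} showed that $\limsup\Lambda(\genus)\leq1/4$. More precisely, $\Lambda(\genus)\leq\frac14+O((\log\genus)^{-2})$; see \cite{FP}.
\item Hide and Magee \cite{HM} proved Buser's conjecture that $1/4$ is approached in large genus. Weil--Petersson random surfaces satisfy $\lambda_1\geq\frac14-o(1)$ by \cite{AM}, and $\lambda_1\geq\frac14-O(\genus^{-c})$ by \cite{HMT}. Very recently He, Sun and Wu \cite{HSW} proved that in large genus more than $83\%$ of them have $\lambda_1>1/4$.
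\end{itemize}

The identity term of the Selberg trace formula assigns about $\genus A^{3/2}$ eigenvalues to the interval $[\frac14,\frac14+A]$. The natural scale at the edge of the spectrum is therefore $\genus^{-2/3}$. This is the scale of the analysis in \cite{HSW}, and the first eigenvalue of a random surface is expected to have Tracy--Widom fluctuations of this size \cite{HMT}, as is known for random regular graphs \cite{HMY}. In this paper we show that the best surfaces exceed this scale by a power of the genus.

\begin{theorem}\label{main}
For every $\epsilon>0$ and all sufficiently large $\genus$,
$$
 \Lambda(\genus)\geq\frac14+\genus^{-1/2-\epsilon}.
$$
The inequality holds for a surface that is $(1+\genus^{-3/16})$-bi-Lipschitz to a cover of the Bolza surface.
\end{theorem}

On these surfaces an interval to which the identity term assigns about $\genus^{1/4-3\epsilon/2}$ eigenvalues contains none. All zeros of the Selberg zeta function with $0<\operatorname{Re}s<1$ lie on the critical line and satisfy $|\operatorname{Im}s|\geq\genus^{-1/4-\epsilon/2}$.

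\subsection{Organization of the article and results}
In section \ref{covers} we define a random cover $X$ of the Bolza surface by means of two random permutations, and state a moment estimate for sums over paths with few cycles. In section \ref{resolvent} these sums are used to approximate the resolvent of $X$. Theorem \ref{local} shows that $\lambda_1(X)\geq\frac14-\genus^{-1/2-\epsilon}$ for small $\epsilon$ and describes the resolvent kernel pointwise.

Section \ref{deform} contains the proof of Theorem \ref{main}. Deform $X$ by a small Gaussian holomorphic quadratic differential. To second order, a low eigenvalue is raised by the quadratic term of the metric and lowered by its coupling to the higher eigenfunctions. At $1/4$ these two effects cancel on average (Lemma \ref{average}). We discard the few directions that couple the lowest eigenfunctions strongly to those with eigenvalue below $\frac14+O(\genus^{-1/4})$. This removes part of the second effect and hardly changes the first, so the bottom of the spectrum moves up.

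The appendices contain the geometric and combinatorial estimates, and the explicit integral behind the cancellation.

\subsection{Discussion}
The closest earlier result is \cite{HSW}. We do not use it, or any other theorem on random surfaces. Several ideas come from elsewhere. The homomorphisms onto a free group are those of Baumslag \cite{Ba}, applied to spectral gaps by Louder and Magee \cite{LM}. Hide and Magee \cite{HM} exclude eigenvalues by means of a parametrix. Centered permutation matrices and the removal of small subgraphs with two cycles appear in the work of Friedman \cite{Fr} and Bordenave \cite{Bor}, and our count of paths follows the diagram method of Feldheim and Sodin \cite{FS}. Gaussian steps with a few frozen directions are familiar from discrepancy theory \cite{LoM}. Polynomial bounds for eigenfunctions on uniformly random covers were obtained by a different method in \cite{KT}.

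We do not determine the order of $\Lambda(\genus)-\frac14$. Controlling $k$ eigenvalues imposes about $k^2$ conditions on $6\genus-6$ parameters, which suggests the order $\genus^{-1/3}$. This is only a heuristic.

\section{Random covers of the Bolza surface}\label{covers}

\subsection{Notation}
Fix $0<\epsilon\leq10^{-3}$, let $n=\genus-1$ be large, and put
\begin{gather*}
 \delta=n^{-1/2-3\epsilon},\qquad E=n^{-1/4},\qquad t=n^{-3/16-\epsilon},\qquad \omega=n^{-1/4+\epsilon},\\
 m=\lceil\log^2n\rceil,\qquad \ell=m\delta^{-1/2},\qquad D=2\log(1/\omega).
\end{gather*}
Thus $n^{1/4}\leq\ell\leq n^{0.26}$. We will construct a surface with $\lambda_1\geq\frac14+\delta$, which suffices because $\epsilon$ is arbitrary. Positive constants $C,\kappa$ and those implied by $\lesssim$ do not depend on $n$, and may change from line to line. We write $x\prec y$ if $x\lesssim n^\eta y$ for every fixed $\eta>0$. Functions on surfaces are real valued.

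\subsection{The covers}
Let $Y=\Gamma\backslash\HH$ be the Bolza surface. We use only that it has genus two and that $\lambda_1(Y)>1/4$ (see \cite{Je,SU}). Write $\Gamma=F*_{\langle c\rangle}F'$, where $F=\langle a,b\rangle$ and $F'=\langle a',b'\rangle$ are free and $c=[a,b]=[a',b']$ is a separating simple closed geodesic. Define $\pi:\Gamma\to F$ by
$$
 \pi|_F=\mathrm{id},\qquad \pi(a')=c^mac^{-m},\qquad\pi(b')=c^mbc^{-m}.
$$
Let $w\mapsto\sigma_w$ be the representation of $F$ that sends $a$ and $b$ to independent uniform $n\times n$ permutation matrices. Then $\rho(\gamma)=\sigma_{\pi(\gamma)}$ defines a cover $X$ of $Y$ of degree $n$. If $X$ is connected, it has genus $\genus$, and we write $X=\Gamma_X\backslash\HH$.

Fix a point $o$ on the axis of $c$ and put $|\gamma|=d(o,\gamma o)$. There are $O(e^r)$ elements with $|\gamma|\leq r$. Fix a compact fundamental polygon $\mathcal F$ and a function $0\leq\chi\in C_0^\infty(\HH)$ whose translates $\chi_\gamma(y)=\chi(\gamma^{-1}y)$ sum to one. Let $S=\{\gamma\mid|\gamma|\leq r_0\}$, where the constant $r_0\geq2\operatorname{diam}Y+1$ is so large that the supports of $\chi$ and $\chi_\gamma$ meet only if $\gamma\in S$.

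Elements of $F$ are regarded as reduced words, with length $|w|$. Let $T$ be the set of prefixes of the words in $\pi(S)$. It consists of $O(m)$ words of length $O(m)$. Write $\gamma\sim w$ if $\pi(\gamma)\in TwT^{-1}$. This implies $|w|\lesssim m(|\gamma|+1)$. We call $f:F\to\mathbb R$ \emph{admissible} if
$$
 |f(w)|\leq\sum_{\gamma\sim w,\ |\gamma|\leq2\ell}e^{-|\gamma|/2},
$$
and \emph{long} if this still holds with the sum restricted to $|\gamma|>D$.

\subsection{Sums over paths}
Let $\Pi$ be the orthogonal projection of $\mathbb R^n$ onto the vectors with sum zero. For a letter $\alpha\in\{a^{\pm1},b^{\pm1}\}$ put $\bar\sigma_\alpha=\sigma_\alpha\Pi$. Its entries are $\sigma_\alpha(i,j)-1/n$.

A \emph{path} $p$ consists of a reduced word $w=\alpha_1\cdots\alpha_k$ and arbitrary indices $i_0,\ldots,i_k\in\{1,\ldots,n\}$. Put $\bar\sigma(p)=\prod_r\bar\sigma_{\alpha_r}(i_{r-1},i_r)$. The graph of $p$ has vertices $i_r$ and edges $(i_{r-1},\alpha_r,i_r)$, where $(i,\alpha,j)$ and $(j,\alpha^{-1},i)$ are the same edge. The path is a non-backtracking walk on its graph. The \emph{rank} of a graph is its first Betti number.

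A path is \emph{good} if its graph has rank at most $10$ and has no connected subgraph of rank two with at most $m^3$ edges. It is \emph{critical} if it is not good, but becomes good when its last step is deleted. Let $\BB_w(i,j)$ and $\CC_w(i,j)$ be the sums of $\bar\sigma(p)$ over the good and the critical paths, respectively, from $i$ to $j$ with word $w$. If $w\alpha$ is reduced, then $\BB_w\bar\sigma_\alpha=\BB_{w\alpha}+\CC_{w\alpha}$. Hence the matrices $N_w=\BB_w\sigma_w^{-1}\Pi$ satisfy
\begin{equation}\label{tele}
 N_1=\Pi,\qquad N_w-N_{w\alpha}=\CC_{w\alpha}\sigma_{w\alpha}^{-1}\Pi .
\end{equation}
The following is proved in Appendix \ref{appB}.

\begin{proposition}\label{moments}
The following hold uniformly in $f$, $w$, $i$ and $j$.
\begin{enumerate}
\item[(i)] If $f$ is admissible, then $\EE\|\sum_wf(w)\CC_w\|_{\HS}^2\prec\ell/n$.
\item[(ii)] If $|w|\leq m^2$, then $\EE\|\CC_w\|_{\HS}^2\prec1/n$.
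\item[(iii)] If $f$ is long and $q\geq2$ is a fixed even integer, then
$$\EE\Big|\sum_wf(w)\BB_w(i,j)\Big|^q\prec n^2\omega^q.$$
\end{enumerate}
\end{proposition}

\section{The resolvent on a random cover}\label{resolvent}

For $0\leq A\leq8$ put $s=\frac12+\sqrt A$. The resolvent $(\Delta-\frac14+A)^{-1}$ on $\HH$ has the kernel $k_A(x,y)=\frac1{2\pi}Q_{s-1}(\cosh d)$, where $d=d(x,y)$. Its integral representation (see \cite[Appendices B and C]{SU}) gives $0<k_A\leq k_0$ and $|\partial_sk_A|\lesssim1$. It also shows that, away from the diagonal, $k_A$, $A\partial_Ak_A$ and their first derivatives in $x,y$ are $O(e^{-(1+\sqrt A)d/2})$.

Let $\mathcal H\subset L^2(X)$ be the space of functions of mean zero and let $H=\Delta-\frac14$ on $\mathcal H$. Put $G_A=(H+A)^{-1}$, extended by zero on the constants. Let $\mathcal A$ consist of $E$, $4E$ and the numbers $2^k\delta\leq4$ with $k\geq1$.

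\begin{theorem}\label{local}
With probability tending to one, $X$ is connected, $H\geq-\delta$, and the following hold. There is a function $e\geq0$ on $X$ with $\|e\|_2^2\prec\ell/n$ such that for $A\in\mathcal A$
\begin{equation}\label{law}
 \Big|G_A(x,y)-\sum_{\gamma\in\Gamma_X}(\theta k_A)(x,\gamma y)\Big|\prec\omega+e(x)\|G_A(\cdot,y)\|_2 .
\end{equation}
Here $\theta:\HH\times\HH\to[0,1]$ is independent of $A$, equals $1$ for $d\leq D-C$, and vanishes for $d\geq D+C$. Moreover,
\begin{gather}
 \sup_x\#\{\gamma\in\Gamma_X\mid d(x,\gamma x)\leq D+C\}\prec1,\label{loop1}\\
 \int_X\sum_{1\neq\gamma\in\Gamma_X}\Big(e^{-2d(x,\gamma x)}+\int_\HH e^{-2d(x,y)}(\theta k_0)(x,\gamma y)\,dy\Big)dx\prec\omega^{-1}.\label{loop2}
\end{gather}
\end{theorem}

\begin{proof}
All bounds in probability follow from bounds on moments by Markov's inequality. Functions on $X$ are maps $u:\HH\to\mathbb R^n$ with $u(\gamma x)=\rho(\gamma)u(x)$, and $L^2(X)=L^2(\mathcal F;\mathbb R^n)$. Call $u$ \emph{new} if $\Pi u=u$. The orthogonal complement of the new functions consists of the lifts from $Y$.

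\emph{The approximate resolvent.} Choose a constant $r_1$ such that $\chi_\gamma$ vanishes near $\mathcal F$ for $|\gamma|>r_1$. Put $M_\gamma=\Pi$ for $|\gamma|\leq r_1$, $M_\gamma=N_{\pi(\gamma)}$ for $r_1<|\gamma|\leq\ell$, and $M_\gamma=0$ otherwise. With $M=\sum_\gamma M_\gamma\chi_\gamma$, define
$$
 \mathcal P_Au(x)=\int_\HH k_A(x,y)M(y)u(y)\,dy,\qquad x\in\mathcal F .
$$
Integration by parts gives $\mathcal P_A(H+A)u=u+\mathcal E_Au$ for new $u$, where
$$
 \mathcal E_Au(x)=\int_\HH\big(k_A\Delta M-2\nabla_yk_A\cdot\nabla M\big)u\,dy .
$$
Insert $1=\sum\chi_\gamma$. In the term with index $\gamma$, replace $M$ by $M-M_\gamma$ and $y$ by $\gamma y$. Then $\mathcal E_A$ is given by a kernel on $\mathcal F\times\operatorname{supp}\chi$ of the form
\begin{equation}\label{errker}
 \sum_{h\in S}\sum_{\gamma\in\Gamma}f_{\gamma,h}(x,y)\,(M_{\gamma h}-M_\gamma)\rho(\gamma).
\end{equation}
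In every non-zero term, $f_{\gamma,h}$ and $A\partial_Af_{\gamma,h}$ are $O(e^{-(1+\sqrt A)|\gamma|/2})$. Let $\delta\leq A\leq8$. There are three kinds of terms.

If $|\gamma|$ and $|\gamma h|$ both lie in $(r_1,\ell]$, apply (\ref{tele}) along the segment from $\pi(\gamma)$ to $\pi(\gamma h)$ in the Cayley tree. This writes $(M_{\gamma h}-M_\gamma)\rho(\gamma)$ as a sum of the matrices $\CC_{\pi(\gamma)v}\sigma_v^{-1}\Pi$, $v\in T$, with coefficients $0,\pm1$. Since $\gamma\sim\pi(\gamma)v$, Proposition \ref{moments}(i) applies to the sum over $\gamma$ for each fixed $h$ and $v$.

The boundedly many terms with $|\gamma|\leq r_1$ or $|\gamma h|\leq r_1$ are covered by
\begin{equation}\label{short}
 \EE\|M_\gamma-\Pi\|_{\HS}^2\prec1/n\qquad(|\gamma|\leq D),
\end{equation}
which follows from (\ref{tele}) and Proposition \ref{moments}(ii).

In the remaining terms exactly one of $|\gamma|,|\gamma h|$ exceeds $\ell$, and the matrix is $-\BB_{\pi(\gamma)}\Pi$ or $\BB_{\pi(\gamma h)}\rho(h)^{-1}\Pi$. The coefficients are $O(e^{-m/2})$ times a long function. By Proposition \ref{moments}(iii) these terms contribute less than any power of $n$.

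Thus $\EE\|\mathcal E_A\|_{\HS}^2\prec\ell/n$, and the same holds for $A\partial_A\mathcal E_A$. The Sobolev inequality in the variable $\log A$ gives
$$
 \EE\sup_{\delta\leq A\leq8}\|\mathcal E_A\|_{\HS}^2\prec\ell/n .
$$
So with probability tending to one, $H+A$ is injective on new functions for all these $A$. As $\lambda_1(Y)>1/4$, it follows that $H\geq-\delta$. In particular $X$ is connected.

\emph{The kernel.} On new functions $G_A=\mathcal P_A-\mathcal E_AG_A$. Let $e(x)$ be the sum over $A\in\mathcal A$ of the $L^2$-norms of the rows $\mathcal E_A(x,\cdot)$, where $\mathcal E_A$ is now viewed as a scalar kernel on $X\times X$. By the Cauchy--Schwarz inequality, $\mathcal E_AG_A$ accounts for the last term of (\ref{law}).

The part of $\mathcal P_A$ with $|\gamma|>D$ has the kernel
$$
 \chi(y)\sum_{D<|\gamma|\leq\ell}k_A(x,\gamma y)\BB_{\pi(\gamma)}\Pi.
$$
Proposition \ref{moments}(iii) applies to this sum and to its first derivatives in $x,y$. Take $q$ large, use $W^{1,q}\subset L^\infty$, and sum over the entries and over $\mathcal A$. This shows that all entries are $\prec\omega$, uniformly in $x,y$.

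In the part with $|\gamma|\leq D$ we may replace $M_\gamma$ by $\Pi$. By (\ref{short}) the error is $\prec e^{D/2}n^{-1/2}\leq\omega$. Put $\theta(x,y)=\sum_{|\gamma|\leq D}\chi_\gamma(y)$ for $x\in\mathcal F$, and extend $\theta$ invariantly under $\Gamma$. We obtain the sum in (\ref{law}) minus $n^{-1}\sum_{\gamma\in\Gamma}(\theta k_A)(x,\gamma y)$. It remains to add the part of $G_A$ that acts on lifts, which is $n^{-1}$ times the corresponding kernel of $Y$. These two kernels have the same logarithmic singularity, so their difference is $O(e^{D/2}/n)$. This proves (\ref{law}).

\emph{Short loops.} By Lemma \ref{tame}, $\pi$ is injective on the elements with $|\gamma|\lesssim\log n$, and their images have length at most $m^2$. Expose the permutations step by step along one or two such words, starting from an index $i$. A newly exposed step lands on a previously visited index with probability $O(m^2/n)$. If a non-trivial word fixes $i$, this happens at least once. If two non-commuting words fix $i$, the exposed graph has rank at least two, so it happens at least twice. These events therefore have probability $\prec n^{-1}$ and $\prec n^{-2}$.

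Since $n\cdot e^{2D}n^{-2}=n^{-4\epsilon}$, with probability tending to one the elements with $|\gamma|\leq D+C$ that fix any given index have commuting images. These images lie in a cyclic subgroup of $F$, so there are at most $2m^2+1$ of them. This is (\ref{loop1}).

The left side of (\ref{loop2}) is the same expression for $Y$, with $\gamma$ weighted by the number of fixed points of $\rho(\gamma)$. Where the distance in the factor $e^{-2d}$ is at most $2\log n$, this weight has expectation $\prec1$, and the contribution is $\prec e^{D/2}$. Elsewhere we bound the weight by $n$ and use $\int_{d>2\log n}e^{-2d}\,dy\lesssim n^{-2}$.
\end{proof}

From now on $X$ is a fixed cover with these properties. Let $(\phi_j)$ be an orthonormal basis of $\mathcal H$ with $H\phi_j=H_j\phi_j$, and write $|u|_k^2=\sum_{r\leq k}|\nabla^ru|^2$.

\begin{corollary}\label{density}
There is a function $\tilde e\geq0$ with $\|\tilde e\|_1+\|\tilde e\|_\infty\prec n^{-1/5}$ such that for $4\delta\leq A\leq1$
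$$
 \sum_{H_j\leq A}\frac{|\phi_j|_2^2(x)}{H_j+2\delta}\prec\sqrt A+\omega+\tilde e(x).
$$
For $E\leq A\leq1$ the left side is thus $\prec\sqrt A$, and $\sum_{H_j\leq A}|\phi_j|_2^2\prec A^{3/2}$.
\end{corollary}

\begin{proof}
Increasing $A$ by at most a factor of two, we may assume that $A\in\mathcal A$. Put $\Theta(x)=\|G_{2\delta}(\cdot,x)\|_2^2$. By (\ref{law}), (\ref{loop1}) and $|k_{2\delta}-k_A|\lesssim\sqrt A$,
$$
 \sum_j\frac{(A-2\delta)\phi_j(x)^2}{(H_j+2\delta)(H_j+A)}=(G_{2\delta}-G_A)(x,x)\prec\sqrt A+\omega+e\,\Theta^{1/2}.
$$
For $A=4\delta$ the left side is at least $\frac23\delta\Theta$. Hence $\Theta\prec\omega/\delta+e^2/\delta^2$, and so $e\Theta^{1/2}\prec\omega+e^2/\delta$. For general $A$ the left side is at least $\frac14\sum_{H_j\leq A}\phi_j^2/(H_j+2\delta)$. Elliptic regularity gives $|\phi_j|_2^2(x)\lesssim\int_{B(x,1)}\phi_j^2$ for $H_j\leq2$. We can therefore take $\tilde e(x)=\delta^{-1}\int_{B(x,1)}e^2$, because $\ell/(n\delta)\leq n^{-1/5}$.
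\end{proof}

\section{Deformation of the cover}\label{deform}

Let $P$ be the spectral projection of $H$ for the interval $[-\delta,10E]$, and let $\mathcal L$ be its range. By Corollary \ref{density},
\begin{equation}\label{low}
 \dim\mathcal L\prec n^{5/8},\qquad \sup_X|u|_2^2\prec n^{-3/8}\|u\|_2^2\quad(u\in\mathcal L).
\end{equation}

\subsection{The second variation}
Write the metric locally as $\varrho|dz|^2$. We represent a holomorphic quadratic differential $\varphi\,dz^2$ by $\Phi=\varphi/\varrho$, which is a section of a Hermitian line bundle. For a function $u$ put $\hat u=\partial_z(\varrho^{-1}\partial_zu)$, a section of the same bundle. The trace-free Hessian of $u$ has squared length $8|\hat u|^2$, so Bochner's formula gives
\begin{equation}\label{bochner}
 16\|\hat u\|_2^2=\langle\Delta(\Delta+2)u,u\rangle .
\end{equation}

We use Wolf's parametrization of Teichm\"uller space \cite{Wo}. The equation $\Delta\zeta+2e^\zeta=2+2|\Phi|^2e^{-\zeta}$ has a unique smooth solution, and
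$$
 g_\Phi=2\operatorname{Re}(\varphi\,dz^2)+(e^\zeta+|\Phi|^2e^{-\zeta})\varrho|dz|^2
$$
is a hyperbolic metric. Its area form is $e^\zeta-|\Phi|^2e^{-\zeta}$ times that of $X$. The operator $\mathcal D=2(\Delta+2)^{-1}$ fixes the constants and is a contraction on every $L^p$. For $\|\Phi\|_\infty\leq\frac12$ the maximum principle gives $0\leq\zeta\leq\|\Phi\|_\infty^2$, and then $\zeta=\mathcal D|\Phi|^2+O(\|\Phi\|_\infty^4)$.

Let $\mathfrak q(u)$ be the Dirichlet energy of $u$ minus $(\frac14+\delta)\int u^2$, both taken with respect to $g_\Phi$. Expanding, we get for $u\in\mathcal H$
\begin{equation}\label{form}
 \mathfrak q(u)=\langle(H-\delta)u,u\rangle+V_\Phi(u,u)+W[|\Phi|^2](u,u)+\mathcal R(u,u),
\end{equation}
where $|\mathcal R(u,v)|\lesssim(\|\Phi\|_\infty^3+\delta\|\Phi\|_\infty^2)\|u\|_{H^1}\|v\|_{H^1}$ and
\begin{align*}
 V_\Phi(u,v)&=-\int_X2\operatorname{Re}(\varphi\,dz^2)(\nabla u,\nabla v),\\
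 W[h](u,v)&=\int_Xh\Big(2\nabla u\cdot\nabla v-\tfrac14(\mathcal D-1)(uv)\Big).
\end{align*}
We identify bilinear forms with operators. Since $\operatorname{Re}(\varphi\,dz^2)$ is divergence free, $V_\Phi u=8\operatorname{Re}(\bar\Phi\hat u)$, a function of mean zero. By the min-max principle, $\lambda_1(g_\Phi)\geq\frac14+\delta$ as soon as $\mathfrak q\geq0$ on the subspace $\mathcal H\cap H^1$, which has codimension one.

Let $(\Phi_a)$ be an orthonormal basis over $\mathbb R$ of the holomorphic quadratic differentials, and put $V_a=V_{\Phi_a}$. The Poincar\'e series for the Bergman kernel gives
\begin{equation}\label{bergman}
 \sum_a\Phi_a(x)\overline{\Phi_a(y)}=\beta\sum_{\gamma\in\Gamma_X}\mathsf b(x,\gamma y),\qquad\sum_a\Phi_a(x)\Phi_a(y)=0 .
\end{equation}
Here $\beta=\frac3{2\pi}$, and $\mathsf b$ is the invariant kernel with $\mathsf b(0,z)=(1-|z|^2)^2$ in the disc model. In particular $|\mathsf b|\lesssim e^{-2d}$.

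\begin{lemma}\label{average}
Uniformly for unit vectors $u\in\mathcal L$ and $A\in\{E,4E\}$,
\begin{align*}
 \sum_aW[|\Phi_a|^2](u,u)&=\frac\beta2+o(\sqrt E),\\
 \sum_a\langle G_AV_au,V_au\rangle&=\frac\beta2-\frac\beta3\sqrt A+o(\sqrt E).
\end{align*}
\end{lemma}

\begin{proof}
We have $W[\beta](u,u)=2\beta\langle\Delta u,u\rangle=\frac\beta2+O(E)$. By (\ref{low}),
\begin{equation}\label{Wbound}
 |W[h](u,u)|\prec\min\big(\|h\|_\infty,\ n^{-3/8}\|h\|_1\big).
\end{equation}
By (\ref{bergman}) and (\ref{loop2}), $\|\sum|\Phi_a|^2-\beta\|_1\prec\omega^{-1}$. The first claim follows, as $n^{-3/8}\omega^{-1}=n^{-\epsilon}\sqrt E$.

After unfolding (\ref{bergman}), the second sum becomes
$$
 32\beta\operatorname{Re}\int_X\int_\HH\overline{\hat u(x)}\,\mathsf b(x,y)\,G_A(x,y)\,\hat u(y)\,dy\,dx .
$$
If $G_A$ is replaced by $k_A$, this equals $\frac\beta2-\frac\beta3\sqrt A+O(E)$, by Lemma \ref{integral} and (\ref{bochner}). Since $(1-\theta)k_A\lesssim\omega$ and $\|G_A(\cdot,y)\|_2\lesssim1/E$, the estimate (\ref{law}) gives
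$$
 |G_A-k_A|(x,y)\prec\omega+\sum_{1\neq\gamma\in\Gamma_X}(\theta k_0)(x,\gamma y)+\frac{e(x)}E .
$$
The first term contributes $O(\omega)$, since $\mathsf b$ is integrable. The second contributes $\prec n^{-3/8}\omega^{-1}$, by (\ref{loop2}) and (\ref{low}). The third contributes $\lesssim E^{-1}\|e\|_2\|\hat u\|_2\|\hat u\|_\infty\prec n^{-0.3}$. All three are $o(\sqrt E)$.
\end{proof}

\subsection{Choice of the deformation}
Put $R=P(H+2\delta)^{-1/2}$. Split $R=R_0+R_1$, where $R_0$ is the part with $H\leq n^{-1/2}$. Choose the basis $(\Phi_a)$ so that it diagonalizes the quadratic form
$$
 \mathcal Q(\Phi)=\|R_0V_\Phi R\|_{\HS}^2 .
$$
Call $a$ \emph{frozen} if $\mathcal Q(\Phi_a)>\tau=n^{-1/4+3\epsilon/2}$, and \emph{free} otherwise. With independent standard Gaussians $\xi_a$ put
$$
 \Phi=t\sum_{a\ \mathrm{free}}\xi_a\Phi_a,\qquad V=V_\Phi,\qquad W=W[|\Phi|^2].
$$
In the rest of this section $\EE$ refers to the $\xi_a$, and $\prec$ for a random variable refers to each of its $L^q$-norms, $q<\infty$. We have $\EE|\Phi(x)|^2\lesssim t^2$. As $\Phi$ is holomorphic, Cauchy's estimates and Gaussian moments give $\|\Phi\|_{C^2}\prec t$.

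Let $G=(1-P)(H-\delta)^{-1}$, let $G'$ be its part with $H\leq E^{-1/2}$, and put
$$
 U=W-VG'V .
$$

\begin{proposition}\label{drift}
On $\mathcal L$ we have $\EE U\geq(\frac\beta6-o(1))\,t^2\sqrt E$.
\end{proposition}

\begin{proof}
We first bound $p(x)=\sum_{a\ \mathrm{frozen}}|\Phi_a(x)|^2$. Put $\Phi^{x,1}=\sum_a(\operatorname{Re}\Phi_a(x))\Phi_a$, and define $\Phi^{x,2}$ in the same way with imaginary parts. Then
$$
 \tau p(x)\leq\sum_a|\Phi_a(x)|^2\mathcal Q(\Phi_a)=\mathcal Q(\Phi^{x,1})+\mathcal Q(\Phi^{x,2}).
$$
By (\ref{bergman}), $|\Phi^{x,i}(y)|\lesssim J(x,y)=\sum_{\gamma\in\Gamma_X}e^{-2d(x,\gamma y)}$. This kernel is symmetric and has bounded integral in each variable. The inequalities of Minkowski and Cauchy--Schwarz give
$$
 \mathcal Q(\Phi^{x,i})\lesssim\int_XJ(x,y)\sum_j|\nabla R_0\phi_j(y)|^2\sum_j|\nabla R\phi_j(y)|^2\,dy .
$$
By Corollary \ref{density} the two sums are $\prec\omega+\tilde e(y)$ and $\prec\sqrt E$. So $p$ is the sum of a function with supremum $\prec\tau^{-1}\omega\sqrt E=n^{-\epsilon/2}\sqrt E$ and a function with $L^1$-norm $\prec n^{1/20}\sqrt E$. By (\ref{Wbound}), $W[p]=o(\sqrt E)$ on $\mathcal L$. Lemma \ref{average} now gives $\EE W=t^2(\frac\beta2+o(\sqrt E))$ on $\mathcal L$.

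The function
$$
 \frac{3/2}{h+E}-\frac{1/2}{h+4E}=\frac{h+\frac{11}2E}{(h+E)(h+4E)}
$$
is positive for $h\geq-\delta$ and at least $1/(h-\delta)$ for $h\geq10E$. Therefore $0\leq G'\leq\frac32G_E-\frac12G_{4E}$. Adding the non-negative terms with frozen $a$, we get on $\mathcal L$
$$
 \EE\,VG'V\leq t^2\sum_aV_a\big(\tfrac32G_E-\tfrac12G_{4E}\big)V_a=t^2\Big(\frac\beta2-\frac\beta6\sqrt E+o(\sqrt E)\Big).\qedhere
$$
\end{proof}

\subsection{Main estimates for the deformation}
We use the following bound \cite[Theorem 1.5]{Tr}. If $Z_a$ are $d_1\times d_2$ matrices and $v=\max(\|\sum Z_aZ_a^*\|,\|\sum Z_a^*Z_a\|)$, then
\begin{equation}\label{tropp}
 \mathbb P\Big(\Big\|\sum\xi_aZ_a\Big\|\geq r\Big)\leq(d_1+d_2)e^{-r^2/2v}.
\end{equation}
In particular the norm is $\prec\sqrt v$ when $d_1,d_2\leq n^C$.

Consider operators $K:\mathcal H\to C^\infty(X)$ of rank at most $n^C$. Let $\|K\|_{H^1}$ be the operator norm into $H^1$, and put $\|K\|_*^2=\sup_x\sum_j|K\phi_j|_1^2(x)$. Suppose that the bilinear forms $Z_a$ satisfy
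\begin{equation}\label{bessel}
 \sum_aZ_a(u,v)^2\lesssim r^2\int_X|u|_1^2|v|_1^2 .
\end{equation}
Summing over $u=K\phi_j$ gives $\sum_a\|K^*Z_av\|_2^2\lesssim r^2\|K\|_*^2\|v\|_{H^1}^2$. So for $Z=\sum\xi_aZ_a$, (\ref{tropp}) implies
\begin{equation}\label{gauss}
 \|K^*ZK'\|\prec r\big(\|K\|_{H^1}\|K'\|_*+\|K\|_*\|K'\|_{H^1}\big).
\end{equation}
By Bessel's inequality, $V$ satisfies (\ref{bessel}) with $r=t$. For a fixed quadratic differential $\Psi$, so does $W[\operatorname{Re}(\bar\Psi\Phi)]$, with $r=t\|\Psi\|_\infty$.

For $0\leq\alpha\leq\frac34$ define $K_\alpha=\mathbf 1_{10E<H\leq1}H^{-\alpha}+\mathbf 1_{H>1}H^{-1/2}$. Its norm into $H^1$ is $O(E^{-\alpha})$.

\begin{lemma}\label{first}
We have $\|K_\alpha VK_\alpha\|\prec tE^{-\alpha}$, $\|K_\alpha VP\|\prec t$, and $\|RVR\|\prec n^{-\epsilon/4}$.
\end{lemma}

\begin{proof}
By Corollary \ref{density} and dyadic summation, the first summand of $K_\alpha$ has $\|\cdot\|_*\prec1$, and $\|P\|_*\prec E^{3/4}$. For this summand the first two claims follow from (\ref{gauss}). The second summand is bounded into $H^1$, and for the terms involving it the bound $|V(u,v)|\leq2\|\Phi\|_\infty\|u\|_{H^1}\|v\|_{H^1}$ suffices.

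Next, $\|R_1\|_{H^1}\lesssim n^{1/4}$ and $\|R_1\|_*\leq\|R\|_*\prec E^{1/4}$. So (\ref{gauss}) gives $\|R_1VR_1\|\prec n^{-\epsilon}$. On the span of the free directions $\mathcal Q$ is at most $\tau$ times the squared norm. Hence $\sum_{a\ \mathrm{free}}\langle u,R_0V_aRv\rangle^2\leq\tau$ for unit vectors $u,v$. By (\ref{tropp}) and (\ref{low}), $\|R_0VR\|\prec t(\tau\dim\mathcal L)^{1/2}\prec n^{-\epsilon/4}$. This also bounds the remaining block $R_1VR_0$.
\end{proof}

Since $G$ is $K_{1/4}K_{3/4}$ times a bounded function of $H$, the lemma shows that
\begin{equation}\label{psi}
 GVP=K_{1/4}\Xi\quad\textrm{with}\quad\|\Xi\|\prec t,\qquad\|GVP\|_{H^1}\prec tE^{-1/4}.
\end{equation}

\begin{lemma}\label{second}
We have $\|R(U-\EE U)R\|\prec t^2\delta^{-1/2}\leq n^{-1/8}$.
\end{lemma}

\begin{proof}
Write $U=\mathsf U(\Phi,\Phi)$ with $\mathsf U$ symmetric and bilinear, and let $\Phi'$ be an independent copy of $\Phi$. The pair $(\Phi+\Phi',\Phi-\Phi')$ has the law of $\sqrt2(\Phi,\Phi')$, and $\mathsf U(\Phi,\Phi)-\mathsf U(\Phi',\Phi')=\mathsf U(\Phi+\Phi',\Phi-\Phi')$. By Jensen's inequality it suffices to bound $R\,\mathsf U(\Phi,\Phi')R$.

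We condition on $\Phi$ and apply (\ref{gauss}) to $\Phi'$, using $\|R\|_{H^1}\lesssim\delta^{-1/2}$ and $\|R\|_*\prec E^{1/4}$. The term $W[\operatorname{Re}(\bar\Phi\Phi')]$ contributes $\prec t^2\delta^{-1/2}E^{1/4}$. The other terms are multiples of $K^*V_{\Phi'}R$ and its adjoint, with $K=G'VR$. By (\ref{psi}), $\|K\|_{H^1}\prec tE^{-1/4}\delta^{-1/2}$. It remains to show that $\|K\|_*\prec t$.

For fixed $x$ we have $K\phi_j(x)=V(G'(x,\cdot),R\phi_j)$. By (\ref{bessel}), the Gaussian vector $(K\phi_j(x),\nabla K\phi_j(x))_j$ has mean square at most a constant times
$$
 t^2\|R\|_*^2\sum_{10E<H_j\leq E^{-1/2}}\frac{(1+H_j)|\phi_j|_1^2(x)}{H_j^2}.
$$
The sum is $\prec E^{-1/2}$. For $H_j\leq1$ this follows from Corollary \ref{density}. For $H_j>1$ it follows from the local Weyl bound $\sum_{H_j\leq r}|\phi_j|_1^2\lesssim r^2$, $r\geq1$, whose constant depends only on the injectivity radius \cite[Appendix E]{SU}. So the mean square is $\prec t^2$. The vector is Lipschitz in $x$ with constant $n^C\|\Phi\|_\infty$, and Gaussian tail bounds on a net of polynomially many points give $\|K\|_*\prec t$.
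\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $\Phi$ for which $\|\Phi\|_{C^2}\prec t$ and the bounds of Lemmas \ref{first} and \ref{second} hold, with $\alpha=\frac14,\frac12,\frac34$. Then $g_\Phi$ is $(1+\genus^{-3/16})$-bi-Lipschitz to the metric of $X$. Write $u\in\mathcal H\cap H^1$ as
$$
 u=u_0-\psi+v,\qquad u_0=Pu,\quad\psi=GVu_0,\quad v=K_{1/2}v',\quad Pv'=0 .
$$
We estimate the three parts of (\ref{form}), using $\|\cdot\|$ for the $L^2$-norm.

First, $\langle(H-\delta)v,v\rangle\geq\frac34\|v'\|^2$. The other terms of $\mathfrak q(v)$ are $\prec(tE^{-1/2}+t^2E^{-1})\|v'\|^2$. So $\mathfrak q(v)\geq\frac12\|v'\|^2$.

Second, $\langle(H-\delta)\psi,v\rangle=V(u_0,v)$. The mixed term is therefore
$$
 \mathfrak q(u_0-\psi,v)=-V(\psi,v)+(W+\mathcal R)(u_0-\psi,v).
$$
By (\ref{psi}), $\psi=K_{1/2}\psi'$ with $\|\psi'\|\prec t\|u_0\|$. So the mixed term is $\prec t^2E^{-1/2}\|u_0\|\|v'\|$ in absolute value. Since $t^4/E=n^{-2\epsilon}t^2\sqrt E$, we obtain
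$$
 \mathfrak q(u)\geq\mathfrak q(u_0-\psi)-o(t^2\sqrt E)\|u_0\|^2 .
$$

Third,
\begin{align*}
 \mathfrak q(u_0-\psi)={}&\langle(H-\delta+V+U)u_0,u_0\rangle-\langle(G-G')Vu_0,Vu_0\rangle\\
 &+V(\psi,\psi)+W(\psi,\psi)-2W(u_0,\psi)+\mathcal R(u_0-\psi,u_0-\psi).
\end{align*}
The term with $G-G'$ is $\lesssim E^{3/2}\|\Delta Vu_0\|^2\prec t^2E^{3/2}\|u_0\|^2$. By (\ref{psi}) and Lemma \ref{first}, the second line is $\prec t^3E^{-1/4}\|u_0\|^2=n^{-\epsilon}t^2\sqrt E\|u_0\|^2$ in absolute value.

By Lemmas \ref{first} and \ref{second}, $V+U-\EE U\geq-\frac12(H+2\delta)$ on $\mathcal L$. Together with $H\geq-\delta$ and Proposition \ref{drift} this gives
$$
 \mathfrak q(u)\geq\Big(-\frac52\delta+\Big(\frac\beta6-o(1)\Big)t^2\sqrt E\Big)\|u_0\|^2 .
$$
As $t^2\sqrt E=n^\epsilon\delta$, the right side is non-negative for large $n$. Hence $\lambda_1(g_\Phi)\geq\frac14+\delta$. \qed

\appendix

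\section{Estimates for the homomorphism $\pi$}\label{appA}

Let $L$ be the axis of $c$. An \emph{$r$-spiral} is a geodesic segment of length $r$ within distance $1$ of a $\Gamma$-translate of $L$. Recall that if a geodesic segment stays within bounded distance of a line, it is exponentially close to the line away from its ends.

\begin{lemma}\label{tame}
There is a constant $\kappa_0>0$ with the following property. Call $\gamma$ \emph{tame} if $[o,\gamma o]$ contains no $\kappa_0m$-spiral. Then $\pi$ is injective on the tame elements, and these satisfy $|\gamma|\lesssim|\pi(\gamma)|+m$.
\end{lemma}

\begin{proof}
Suppose that $\gamma\neq1$ and that $[o,\gamma o]$ contains no $3\kappa_0m$-spiral. Write $\gamma=c^{j_0}y_1c^{j_1}\cdots y_rc^{j_r}$, where the $y_i$ lie alternately in $F\setminus\langle c\rangle$ and $F'\setminus\langle c\rangle$ and are shortest in their double cosets of $\langle c\rangle$. Put $\gamma_0=1$, $\gamma_i=c^{j_0}y_1\cdots c^{j_{i-1}}y_i$ and $L_i=\gamma_iL$. Each $L_i$ separates $L_{i-1}$ from $L_{i+1}$, so $[o,\gamma o]$ meets all these lines.

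The groups $F,F'$ are quasi-isometrically embedded and the $y_i$ are shortest. So the nearest point projections of $L_{i-1}$ and $L_{i+1}$ to $L_i$ lie within bounded distance of $\gamma_io$ and $\gamma_ic^{j_i}o$. For $i=0$ and $i=r$ use the points $o$ and $\gamma o$ in place of the missing lines. Thus $[o,\gamma o]$ contains a spiral of length $\kappa|j_i|-C$ along $L_i$. If $\kappa_0$ is small, then $|j_i|\leq m/2$ for all $i$.

Now $\pi(\gamma)=c^{k_0}\bar y_1c^{k_1}\cdots\bar y_rc^{k_r}$, where $\bar y_i$ is the copy of $y_i$ in $F$ and $|k_i|\geq m/2$ for $0<i<r$. Only boundedly many letters cancel in any word $c^k\bar y_ic^{k'}$, because $\bar y_i$ is shortest and distinct translates of the axis of $c$ in the Cayley tree have bounded overlap. Hence $\pi(\gamma)\neq1$, and $|\gamma|\lesssim|\pi(\gamma)|+m$.

Finally, suppose that $\gamma\neq\gamma'$ have the same image. Then $[\gamma o,\gamma'o]$ contains a $3\kappa_0m$-spiral. Since triangles are thin, $[o,\gamma o]$ or $[o,\gamma'o]$ contains a spiral of length $\frac32\kappa_0m-C$. So they are not both tame.
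\end{proof}

For $0\leq\vartheta\leq1$ put $a_\vartheta(w)=\sum_{\gamma\sim w,\,|\gamma|\leq n}e^{-(1/2+\vartheta)|\gamma|}$. Note that $a_\vartheta(w^{-1})=a_\vartheta(w)\leq a_0(w)$.

\begin{lemma}\label{weights}
For $0<\vartheta\leq1$ and fixed $\eta>0$,
$$
 \sum_wa_\vartheta(w)^2\leq\frac{m^C}\vartheta,\qquad\sum_wa_0(w)^{2+\eta}\leq m^C,\qquad\sum_{|w|\leq m^3}a_0(w)^2\leq m^C .
$$
Moreover $a_0(w)\leq e^{-\kappa m}$ if $|w|\geq m^2$, and every long $f$ satisfies $|f|\leq m^C\omega$.
\end{lemma}

\begin{proof}
Let $f_1$ be the push-forward under $\pi$ of the weights $e^{-|\gamma|/2}$ on tame elements with $|\gamma|\leq2n$. Let $f_2$ be the same for the elements with $|\gamma|\leq n$ that are not tame. We claim that $\|f_2\|_2\leq e^{-\kappa m}$.

By Lemma \ref{tame}, $\|f_1\|_2^2\lesssim n$. Haagerup's inequality \cite{Ha} states that convolution with a function $f$ supported on words of length at most $r$ has norm at most $(r+1)^{3/2}\|f\|_2$ on $\ell^2(F)$. So convolution with $f_1$ has norm at most $n^3$.

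If $\gamma$ is not tame, choose a maximal family of disjoint spirals of length $\kappa_0m/2$ in $[o,\gamma o]$, and move their endpoints to nearest points of $\Gamma o$. This gives $\gamma=\gamma_0h_1\gamma_1\cdots h_k\gamma_k$ with $k\geq1$ and
$$
 |\gamma|\geq\sum|\gamma_i|+k(\kappa_0m/2-C).
$$
The $\gamma_i$ are tame by maximality. The $h_i$ belong to a set of bounded size, since $o$ and $h_io$ are close to a common translate of $L$ and $|h_i|=\kappa_0m/2+O(1)$. Therefore $\|f_2\|_2\leq n\sum_{k\geq1}(Cn^3e^{-\kappa_0m/4})^k$, which proves the claim.

The function $a_\vartheta$ is a sum of $|T|^2$ translates of a push-forward, and by the claim only the tame elements matter. On these $\pi$ is injective. The three sums are then controlled by
$$
 \sum_\gamma e^{-(1+2\vartheta)|\gamma|}\lesssim\frac1\vartheta,\qquad\sum_\gamma e^{-(1+\eta/2)|\gamma|}\lesssim1,\qquad\sum_{|\gamma|\lesssim m^3}e^{-|\gamma|}\lesssim m^3 .
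$$
The two pointwise bounds follow in the same way. For the first, note that $\gamma\sim w$ and $|w|\geq m^2$ force $|\gamma|\gtrsim m$.
\end{proof}

\begin{lemma}\label{factor}
If $f$ is admissible and $w=w_1\cdots w_k$ without cancellation, then $|f(w)|\leq C^ke^{2\vartheta\ell}\prod_ra_\vartheta(w_r)$ for $0\leq\vartheta\leq1$.
\end{lemma}

\begin{proof}
Let $\gamma\sim w$, say $vw\in\pi(\gamma)T$ with $v\in T$. Choose $1=h_0,\ldots,h_N=\gamma$ with $h_{i-1}^{-1}h_i\in S$ such that the points $h_io$ follow $[o,\gamma o]$ in order, at bounded distance. The sets $\pi(h_i)T$ are subtrees of the Cayley tree, and consecutive ones meet. So their union contains the vertices $vw_1\cdots w_r$, and the first index $i_r$ at which this vertex appears is non-decreasing in $r$. Set $i_0=0$, reset $i_k=N$, and put $\gamma_r=h_{i_{r-1}}^{-1}h_{i_r}$. Then $\gamma=\gamma_1\cdots\gamma_k$, $\gamma_r\sim w_r$, $|\gamma_r|\leq n$ and $\sum|\gamma_r|\leq|\gamma|+Ck$. Summing over $|\gamma|\leq2\ell$ gives the claim.
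\end{proof}

\section{Estimates on sums over paths}\label{appB}

Fix $q$ and the indices $i,j$. We consider $q$-tuples of non-empty good or critical paths $p_\nu$ from $i$ to $j$, whose words $w_\nu$ lie in the support of an admissible $f$. Each path has $O(m\ell)$ steps. The \emph{weight} of the tuple is $\prod|f(w_\nu)|\cdot|\EE\prod\bar\sigma(p_\nu)|$.

Let $\mathcal U$ be the union of the graphs of the paths, and let $b$ be its rank. Cut $\mathcal U$ into \emph{segments} at $i$, at $j$, and at the vertices of degree at least three. Counting degrees shows that their number is $s\leq3b+1$. Each segment carries a reduced word and is always traversed in full. Call it \emph{single}, \emph{double} or \emph{heavy} if it is traversed once, twice or more often in total.

\begin{lemma}\label{expect}
If $\mathcal U$ has $k$ edges, of which $k_1$ lie on single segments, then $|\EE\prod\bar\sigma(p_\nu)|\leq C^sn^{-k}10^{-k_1}$.
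\end{lemma}

\begin{proof}
By independence we may treat one permutation. Its edges $x$ correspond to matrix entries $\sigma(x)\in\{0,1\}$. Let $I$ be the set of edges that are traversed once and share neither row nor column with another edge. As words are reduced, only the first and last edges of a single segment can fail this condition.

For any other edge, of multiplicity $\mu$, write $(\sigma(x)-\frac1n)^\mu=\alpha_\mu\sigma(x)+(-\frac1n)^\mu$, where $|\alpha_\mu|\leq1$, and expand the product. Let $I'$ be the set of edges at which the first term is chosen. If two of them share a row or a column, the expectation is zero.

Otherwise, let $\xi$ have the density $\xi^ne^{-\xi}/n!$ on $(0,\infty)$ and put $y=n/\xi$. The probability that $r$ entries in distinct rows and columns all equal one is $(n-r)!/n!=\EE\xi^{-r}$. Hence
$$
 \EE\prod_{x\in I'}\sigma(x)\prod_{x\in I}\Big(\sigma(x)-\frac1n\Big)=n^{-|I'|-|I|}\,\EE\,y^{|I'|}(y-1)^{|I|}.
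$$
We have $|y-1|\leq\frac1{10}\max(y,1/y)^{10}$, and $\EE y^r\leq2$ for integers $r$ with $|r|\leq n^{1/3}$. So the last expectation is at most $4\cdot10^{-|I|}$ in absolute value. In the sum over $I'$, an edge outside $I$ contributes $2/n$ if $\mu=1$, and at most $n^{-1}(1+n^{-1})$ otherwise.
\end{proof}

The \emph{excess} of a path is $\sum_x(\mu_x-3)_+$, where $\mu_x$ counts its own traversals of the edge $x$.

\begin{lemma}\label{walks}
At most $m^{C(1+r/m^2)}$ good or critical paths from $i$ to $j$ have a given graph and excess $r$.
\end{lemma}

\begin{proof}
There are boundedly many choices for the last edge of a critical path, so we consider good paths. Cut the graph at $i$, $j$ and its own branch vertices into at most $31$ arcs. The arcs with at least $m^2$ edges are traversed at most $k=\lfloor93+r/m^2\rfloor$ times in total, and there are at most $C^k$ sequences of such traversals.

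The other arcs have fewer than $m^3$ edges in total, so each component of their union has rank at most one. A non-backtracking walk in such a component is determined, up to two choices, by its endpoints and its length. There are at most $k+1$ of these intermediate walks, of total length at most $r+3m^3$. The number of choices of their lengths is at most $\binom{r+3m^3+k+1}{k+1}\leq(Cm^3)^{k+1}$.
\end{proof}

The \emph{type} of a tuple records the abstract graph whose edges are the segments, with $i,j$ marked. It also records which segments are single, double or heavy, and which are used by each path. There are at most $C^{b+1}(b+1)^b$ types of rank $b$, since such a graph is obtained from a tree by pairing $2b$ of its leaves.

\begin{lemma}\label{type}
The total weight of the tuples of a given type with $s_2$ double segments is at most
$$
 m^{C(b+1)}\,n^{-b}\Big(\frac\ell{b+1}\Big)^{s_2}.
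$$
This bound has the following refinements.
\begin{enumerate}
\item[(a)] Segments that are required to have at most $m^3$ edges need not be counted in $s_2$.
\item[(b)] Let $f$ be long, and fix $0<\eta<1$. Suppose that $q_0$ paths are \emph{redundant}, meaning that every segment they use is used by at least two of the other $q-q_0$ paths. Then the bound gains a factor $\omega^{(1-\eta)q_0}$.
\item[(c)] If $f$ is instead the indicator of one word of length at most $m^2$, the bound holds with $s_2=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A tuple of the given type is determined by the words on the segments, the indices at the vertices, and the walks. If $\mathcal U$ has $k$ edges, it has $k-b$ vertices other than $i$. So the sum over the indices and Lemma \ref{expect} give the factor $C^sn^{-b}10^{-k_1}$.

Mark all traversals of single and double segments, and three traversals of each heavy segment. In case (b), choose at least two of the three on paths that are not redundant. Cut each word $w_\nu$ into its marked traversals and at most $3s+1$ remaining stretches. Cut each stretch into blocks of $m^2$ letters and one remainder. Apply Lemma \ref{factor} with $\vartheta=\min(1,(b+1)/\ell)$. For a redundant path first use $|f|\leq(m^C\omega)^{1-\eta}|f|^\eta$.

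By Lemma \ref{weights}, a remainder contributes at most $m^C$, and a block at most $e^{-\kappa m}$ with $\kappa=\kappa(\eta)$. A path of excess $r$ has at least $r/m^2-3s-1$ blocks. By Lemma \ref{walks}, the sum over its walks costs at most
$$
 \sum_{r\geq0}m^{C(1+r/m^2)}\min\big(1,e^{-\kappa m(r/m^2-3s-1)}\big)\leq m^{C(s+1)}.
$$

It remains to sum the marked factors over the words on the segments. A single segment gives $\sum_w10^{-|w|}a_0(w)\leq m^C$. A heavy segment gives at most $m^C\sum_wa_0(w)^{2+\eta}\leq m^C$. A double segment gives $\sum_wa_\vartheta(w)^2\leq m^C\ell/(b+1)$, where we use $b\lesssim m\ell$. In case (a) it gives $m^C$.

In case (c) there are at most $m^C$ words for each segment, and at most $m^C$ walks for each path.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
Since $b\lesssim m\ell$, we have
\begin{equation}\label{simplex}
 (b+1)^b\Big(\frac\ell{b+1}\Big)^{s_2}\leq m^{C(b+1)}\ell^{\max(s_2,\,b-2)}.
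\end{equation}
This absorbs the number of types. Recall that $\ell^3/n\leq n^{-0.22}$.

(i) Take $q=2$ and sum over $i$ and $j$. The sum over $j$ is already contained in the sum over the indices in Lemma \ref{type}, and the sum over $i$ gives a factor $n$. The pairs with $b\geq11$ contribute
$$
 n\sum_{b\geq11}m^{Cb}n^{-b}\ell^{3b+1}\prec\ell/n .
$$
In any other pair, the graph of $p_1$ contains a connected subgraph of rank two without leaves and with at most $m^3$ edges. It is a union of segments, which can be specified in $2^s$ ways. It contains the last edge of $p_1$, and hence $j$. Contracting it leaves a graph of rank $b-2$ with at most two vertices of degree less than three. So there are at most $3b-5$ other segments. By (a) and (\ref{simplex}) these pairs contribute $n\sum_{b\geq2}m^{Cb}n^{-b}\ell^{3b-5}\prec\ell/n$.

(ii) Here $2\leq b\leq2m^2$, and (c) gives $n\sum_{b\geq2}(m^C/n)^b\prec1/n$.

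(iii) The empty word contributes at most $m^C\omega$ to the sum and can be omitted. Fix a type. Let $\mathcal U_0$ be the union of the components of $i$ and $j$ in the graph formed by $i$, $j$ and the heavy segments. Let $b_0$ be its rank. Contract each of these components to a point, and let $s'$ be the number of remaining segments. Then $s'\geq s_2$ and $s'\geq b-b_0$.

Suppose that $q_1$ paths use a segment that is not heavy. Each of them leaves $\mathcal U_0$ along such a segment and enters it along such a segment. These segments are traversed at most twice, so the contracted vertices have total degree at least $q_1$. All other vertices have degree at least three, and therefore
$$
 s'\leq3(b-b_0)+3-q_1 .
$$

The other $q-q_1$ paths lie in $\mathcal U_0$. Go through them in order, and select a path whenever it has an edge not covered by the paths selected before. Each selected path after the first increases the rank of the union, so at most $b_0+1$ are selected. Repeat this once with the unselected paths. The paths that are left are redundant, and their number is $q_0\geq q-q_1-2b_0-2$.

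By (b) and (\ref{simplex}), the types with given $b$, $b_0$, $q_0$ and $q_1$ contribute at most
$$
 m^{C(b+1)}\Big(\frac{\ell^3}n\Big)^{b-b_0}\Big(\frac\ell n\Big)^{b_0}\ell^{3-q_1}\omega^{(1-\eta)q_0}\leq m^{C(b+1)}n^{-b/5}\ell^3\omega^{(1-\eta)(q-2)}.
$$
Here we used $\ell^{-1}\leq\omega$ and $\ell/n\leq n^{-1/5}\omega^2$. The sum over these parameters converges. The claim follows because $\ell^3\omega^{-2}\leq n^2$ and $\eta$ is arbitrary.
\end{proof}

\section{An integral of the resolvent kernel}\label{appC}

\begin{lemma}\label{integral}
Let $\phi$ be a bounded solution of $\Delta\phi=\lambda\phi$ on $\HH$. For $\lambda$ near $1/4$ and small $A>0$,
$$
 \int_\HH\mathsf b(x,y)k_A(x,y)\hat\phi(y)\,dy=\frac{2I(A,\lambda)}{\lambda(\lambda+2)}\,\hat\phi(x),
$$
where $I(A,\lambda)$ is real and equals $\frac18-\frac1{12}\sqrt A+O(A+|\lambda-\frac14|)$.
\end{lemma}

\begin{proof}
Take $x=0$ in the disc model and put $u=|z|^2/(1-|z|^2)$. Then $\varrho=4(1+u)^2$ and $\mathsf b(0,z)=(1+u)^{-2}$, and radial functions are integrated against $4\pi\,du$. The radial eigenvalue equation is
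$$
 \mathsf Lf=(u(1+u)f')'+\lambda f=0.
$$
Let $f=\sum_kf_ku^k$ be its regular solution with $f_0=1$. Then
$$
 (k+1)^2f_{k+1}=-(k(k+1)+\lambda)f_k .
$$
Only the second angular mode of $\phi$ contributes to either side of the formula. It is a multiple of $\phi_2=z^2(1+u)^2f''(u)$. Using $z\partial_zu=u(1+u)$ we find
$$
 \hat\phi_2=\tfrac14(1+u)^2(u^2f'')'',\qquad\hat\phi_2(0)=\tfrac14\lambda(\lambda+2).
$$
This proves the formula, with
$$
 I(A,\lambda)=\int_0^\infty Q(u)\,(u^2f'')''\,du,\qquad Q(u)=Q_{s-1}(1+2u),\quad s=\tfrac12+\sqrt A .
$$
For $\lambda$ in a complex neighborhood of $1/4$ we have $(u^2f'')''=O((1+u)^{-2})$. So $I$ is Lipschitz in $\lambda$, uniformly in $A$, and it suffices to compute it for $\lambda=s(1-s)=\frac14-A$.

Put $h=(u^2(3+2u)f'')'$. By the recursion, its Taylor coefficients are $h_k=-k((k+1)(k+2)+3\lambda)f_k$. The $k$-th coefficient of $\mathsf Lh$ is therefore
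\begin{align*}
 (k+1)^2h_{k+1}+(k(k+1)+\lambda)h_k&=3(k(k+1)+\lambda)((k+1)(k+2)+\lambda)f_k\\
 &=3(k+1)^2(k+2)^2f_{k+2}.
\end{align*}
Thus $\mathsf Lh=3(u^2f'')''$. Since $\mathsf LQ=0$, Green's formula gives
$$
 3I=\Big[u(1+u)(Qh'-Q'h)\Big]_0^\infty .
$$
The term at $0$ vanishes because $h(0)=0$. At infinity $f$ is asymptotic to a multiple of $u^{s-1}$ and $Q$ to a multiple of $u^{-s}$, and these expansions may be differentiated. So $h\sim2s(s-1)(s-2)f$. The Wronskian is $u(1+u)(Qf'-Q'f)=\frac12$, as $Q\sim-\frac12\log u$ at $0$. Hence
$$
 I=\tfrac13s(1-s)(2-s)=\tfrac13\big(\tfrac14-A\big)\big(\tfrac32-\sqrt A\big).\qedhere
$$
\end{proof}

\end{document}
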